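\documentclass[12pt]{article}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bG}{\mathbf{\Gamma}}
\newcommand{\bS}{\mathbf{\Sigma}}
\newcommand{\bP}{\mathbf{\Pi}}
\newcommand{\bD}{\mathbf{\Delta}}
\newcommand{\bd}{\boldsymbol{\delta}}
\newcommand{\WF}{{\sf WF}}
\newcommand{\rest}{\restriction}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{review}[theorem]{Review}

\title{A diagonal game for unreachability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Hjorth (for $n=0$) and Sargsyan (for all $n$) used inner model theory to prove from ${\sf ZF+AD+DC}$ that every well-ordered sequence of distinct $\bS^1_{2n+2}$ sets is shorter than $\bd^1_{2n+2}$. We give a short classical proof. It uses one game on the integers, the prewellordering property of $\bP^1_{2n+1}$, and the Kunen--Martin bound on well-founded relations. The same argument proves Sargsyan's conjecture on regular Suslin cardinals.
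\end{abstract}

Under the Axiom of Determinacy, a well-ordered list of distinct sets of reals can be long only if its members are complicated. For instance, the sets of codes for the various countable ordinals form a list of $\omega_1$ distinct Borel sets, but Harrington \cite{Harrington} showed that no list of this length fits inside one level of the Borel hierarchy. We use the terminology of \cite{Sargsyan} for results of this kind.

\begin{definition}
An ordinal $\lambda$ is \emph{$\bG$-unreachable} if no sequence $(A_\alpha:\alpha<\lambda)$ of sets in the pointclass $\bG$ has pairwise distinct terms.
\end{definition}

As usual, $\bd^1_m$ denotes the supremum of the lengths of the $\bD^1_m$ prewellorderings of the reals. Kechris \cite{Kechris} proved from ${\sf AD}$ that $\bd^1_{2n+2}$ is $\bD^1_{2n+1}$-unreachable. He conjectured the same for $\bD^1_{2n+2}$, and even for $\bS^1_{2n+2}$. Jackson \cite{JacksonPart} proved the first conjecture, using the strong partition property of $\bd^1_{2n+1}$. Jackson and Martin proved the second for sequences that are monotone under inclusion (see \cite{JacksonPart}). The full second conjecture was proved by Hjorth \cite{Hjorth} for $n=0$ and by Sargsyan \cite{Sargsyan} in general.

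\begin{theorem}[Hjorth, Sargsyan]\label{main}
Assume ${\sf ZF+AD+DC}$. For every $n<\omega$, the ordinal $\bd^1_{2n+2}$ is $\bS^1_{2n+2}$-unreachable.
\end{theorem}

The earlier proofs known to us all use mice with Woodin cardinals. The one in \cite{Sargsyan} combines directed systems of iterates, the extender algebra, backgrounded constructions and $\Pi^1_{2n+2}$-iterability. Levinson, Neeman and Sargsyan \cite{LNS} found a second proof, again by inner model theory.

Here we show directly that a counterexample to Theorem~\ref{main} yields an undetermined game. The argument uses so little about the projective sets that we state it for abstract pointclasses. For a pointclass $\bS$, let $\theta(\bS)$ be the supremum of the lengths of the well-founded relations in $\bS$. The term \emph{$\bP^1_1$-like} is defined in Review~\ref{pointclasses}.

\begin{theorem}\label{general}
Assume ${\sf ZF+AD+DC}_{\bR}$. If $\bG$ is $\bP^1_1$-like and $\bS=\exists^{\bR}\bG$, then $\theta(\bS)$ is $\bS$-unreachable.
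\end{theorem}

We prove Theorem~\ref{general} from the definitions. Theorem~\ref{main} is the case $\bG=\bP^1_{2n+1}$, by the two classical facts in Review~\ref{projective}. Other choices of $\bG$ give the next statement. It was conjectured in \cite{Sargsyan}, and proved in \cite{LNS} for inductive-like pointclasses in $L(\bR)$. We write $S(\kappa)$ for the class of $\kappa$-Suslin sets.

\begin{corollary}\label{suslin}
Assume ${\sf ZF+AD}^+$. If $\kappa$ is an uncountable regular Suslin cardinal, then $\kappa^+$ is $S(\kappa)$-unreachable.
\end{corollary}

Our game combines two old ideas. The first is to have both players produce $\omega$-sequences of ordinal codes, to penalize the first bad code, and to read the payoff from the supremum. This comes from Solovay's proof that $\omega_1$ is measurable and from its extensions to the projective ordinals by Martin and Kunen (see \cite{KechrisAD}). Kunen's version, whose codes name well-founded relations, is the closest to ours. The second idea is to enumerate one object until a semi-decidable event occurs and then to change course, as in the proof of the Rice--Shapiro theorem (see \cite{Rogers}). Here the event is that the real played by I belongs to the set named by II, and it decides which of two suprema is used.

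\section{Notation and terminology}

We work in ${\sf ZF+AD+DC}_{\bR}$. We write $\bR$ for $\omega^\omega$ and identify its finite and countable powers with $\bR$ by fixed homeomorphisms. In particular, $\langle u,v\rangle$ is the real coding the pair $(u,v)$. Sections are written $R_p=\{q:(p,q)\in R\}$.

\begin{review}\label{pointclasses}\textbf{Pointclasses and well-founded relations.}
\begin{enumerate}
\item A pointclass $\bG$ has the \emph{prewellordering property} if every $P\in\bG$ has a \emph{$\bG$-norm}. This is a map $\varphi$ from $P$ to the ordinals such that, if we put $\varphi(s)=\infty$ for $s\notin P$, the relations
\[
s<^*t\iff \varphi(s)<\varphi(t),\qquad
s\leq^*t\iff s\in P\ \wedge\ \varphi(s)\leq\varphi(t)
\]
are both in $\bG$. Here $\infty$ is larger than every ordinal.

\item We call $\bG$ \emph{$\bP^1_1$-like} if it contains the closed sets, has a universal set and the prewellordering property, and is closed under continuous preimages, countable unions, countable intersections and $\forall^{\bR}$. The class $\exists^{\bR}\bG$ of projections of $\bG$ sets then contains $\bG$. It is closed under continuous preimages, countable unions, countable intersections and $\exists^{\bR}$.

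\item By ${\sf DC}_{\bR}$, a relation $R\subseteq\bR^2$ is well-founded if and only if there is no sequence $(u_k:k<\omega)$ with $(u_{k+1},u_k)\in R$ for all $k$. We then write $|R|$ for its length, that is, its ordinal rank. If $\bS=\exists^{\bR}\bG$ is as in clause 2, then every well-founded $R\in\bS$ satisfies $|R|<\theta(\bS)$, because we can put a new point on top of a copy of $R$.
\end{enumerate}
\end{review}

\begin{review}\label{projective}\textbf{The projective pointclasses.}
\begin{enumerate}
\item $\bP^1_{2n+1}$ is $\bP^1_1$-like. Its prewellordering property comes from the First Periodicity Theorem of Martin and Moschovakis \cite[4B and 6B]{Moschovakis}.

\item $\theta(\bS^1_{2n+2})=\bd^1_{2n+2}$. The inequality $\geq$ holds by definition. For $\leq$, the Kunen--Martin theorem says that a $\kappa$-Suslin well-founded relation has length less than $\kappa^+$. Every $\bS^1_{2n+2}$ set is $\bd^1_{2n+1}$-Suslin, and $(\bd^1_{2n+1})^+=\bd^1_{2n+2}$. See \cite{KechrisAD} or \cite[Theorems 2.6 and 2.18]{Jackson}.
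\end{enumerate}
\end{review}

\section{Codes and stages}

Fix a $\bP^1_1$-like pointclass $\bG$, and set $\bS=\exists^{\bR}\bG$ and $\theta=\theta(\bS)$. For Theorem~\ref{main}, these are $\bP^1_{2n+1}$, $\bS^1_{2n+2}$ and $\bd^1_{2n+2}$.

Let $P\subseteq\bR^3$ be a $\bG$ set that is universal for the $\bG$ subsets of $\bR^2$, and let $\varphi$ be a $\bG$-norm on $P$. Define
\[
U=\{(y,x):\exists w\ (y,x,w)\in P\},\qquad
\rho(y,x)=\min_{w\in\bR}\varphi(y,x,w).
\]
Then $U$ is a universal $\bS$ set, and $x\in U_y$ if and only if $\rho(y,x)<\infty$. We think of $\rho(y,x)$ as the stage at which $x$ enters $U_y$. For $e\in\bR$ and $\xi$ an ordinal or $\infty$, let
\[
W_e=\{(u,v):\langle u,v\rangle\in U_e\},\qquad
W_e^\xi=\{(u,v):\rho(e,\langle u,v\rangle)<\xi\}.
\]
Thus $W_e^\xi\subseteq W_e$ and $W_e^\infty=W_e$. Let $\WF$ be the set of $e$ such that $W_e$ is well-founded. The ordinals $|W_e|$ with $e\in\WF$ are unbounded in the limit ordinal $\theta$.

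\begin{lemma}\label{bounded}
Suppose that $X\subseteq\bR$ and $R\subseteq\bR\times\bR^2$ are in $\bS$, and that $R_p$ is well-founded for every $p\in X$. Then $\sup_{p\in X}|R_p|<\theta$.
\end{lemma}
\begin{proof}
The relation $\{(\langle p,u\rangle,\langle p,v\rangle):p\in X\wedge(u,v)\in R_p\}$ is well-founded and belongs to $\bS$. It contains a copy of $R_p$ for each $p\in X$.
\end{proof}

For a sequence $c=(c_i:i<\omega)\in\WF^\omega$, put $\|c\|=\sup_{i<\omega}|W_{c_i}|$. Lemma~\ref{bounded}, applied to $X=\{c_i:i<\omega\}$, shows that $\|c\|<\theta$.

\begin{lemma}\label{stages}
The following conditions on reals define sets in $\bS$.
\begin{enumerate}
\item $(u,v)\in W_e^{\rho(y,x)}$.
\item $x\in U_y$ and $W_e^{\rho(y,x)}$ is well-founded.
\end{enumerate}
\end{lemma}
\begin{proof}
The first condition is equivalent to
\[
\exists w\ \forall w'\quad (e,\langle u,v\rangle,w)<^*(y,x,w').
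\]
We claim that the second is equivalent to
\[
\exists w\ \forall (u_k:k<\omega)\ \exists k\ \forall w'\quad
(y,x,w)\leq^*(e,\langle u_{k+1},u_k\rangle,w').
\]
Indeed, the part following $\exists w$ says that $(y,x,w)\in P$ and that $W_e^{\varphi(y,x,w)}$ is well-founded. Since $W_e^\xi$ increases with $\xi$, this holds for some $w$ exactly when it holds for a $w$ minimizing $\varphi(y,x,w)$. In both formulas, the part following $\exists w$ is in $\bG$.
\end{proof}

\section{The proof of Theorems \ref{main} and \ref{general}}

Suppose that $(A_\alpha:\alpha<\theta)$ is a sequence of pairwise distinct sets in $\bS$. We define a game in which neither player has a winning strategy.

\subsection{The idea of the proof}

The players jointly build an ordinal $\gamma<\theta$, and II must produce a real $y$ with $U_y=A_\gamma$. As in Solovay's game, boundedness lets a player who faces a fixed winning strategy dictate $\gamma$. This rules out a winning strategy for I.

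To rule out one for II, we let I name a real $x$, and we have the players build two ordinals. The first serves as $\gamma$ if $x\notin U_y$, and the second if $x\in U_y$. If I can dictate the respective values $\alpha$ and $\beta$, and names some $x\in A_\alpha\setminus A_\beta$, then no $y$ is correct.

The one obstacle is that ``$x\notin U_y$'' is not a $\bS$ condition, so Lemma~\ref{bounded} does not apply to the runs in which the first ordinal is used. We therefore test the codes for the first ordinal in \emph{every} run, but only below the stage at which $x$ enters $U_y$.

\subsection{The game}

The players alternately play integers. Player I thereby produces a triple $(x,a^0,a^1)$ and player II a triple $(y,b^0,b^1)$, both in $\bR\times\bR^\omega\times\bR^\omega$. Given such a run, set
\[
\xi=\rho(y,x),\qquad
\eps=\begin{cases}0&\text{if }x\notin U_y,\\ 1&\text{if }x\in U_y,\end{cases}
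\]
and form the following list of relations, of order type $\omega+\omega$:
\begin{equation}\label{list}
W^\xi_{a^0_0},\ W^\xi_{b^0_0},\ W^\xi_{a^0_1},\ W^\xi_{b^0_1},\ \ldots\ ;\qquad
W_{a^1_0},\ W_{b^1_0},\ W_{a^1_1},\ W_{b^1_1},\ \ldots
\end{equation}
The entries coming from $a^0,a^1$ belong to I, and those coming from $b^0,b^1$ belong to II. The winner is decided as follows.
\begin{enumerate}
\item If some entry of \eqref{list} is ill-founded, then the player who owns the first such entry loses.
\item Otherwise $a^\eps,b^\eps\in\WF^\omega$, since $\xi=\infty$ when $\eps=0$. Let
\[
\gamma=\max(\|a^\eps\|,\|b^\eps\|)<\theta.
\]
Then II wins if and only if $U_y=A_\gamma$.
\end{enumerate}

\subsection{Dictating the ordinal}

\begin{lemma}\label{dictate}
Let $\sigma$ be a winning strategy for either player. There is a set $C\subseteq\WF^\omega$ with the following properties.
\begin{enumerate}
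\item The set $\{\|c\|:c\in C\}$ is unbounded in $\theta$.
\item If the opponent plays $(z,c^0,c^1)$ against $\sigma$, where $z\in\bR$ and $c^0,c^1\in C$, then all entries of \eqref{list} are well-founded and $\gamma=\|c^\eps\|$.
\end{enumerate}
\end{lemma}
\begin{proof}
For an arbitrary play $p=(z,c^0,c^1)$ of the opponent, let $(z',d^0,d^1)$ be the triple that $\sigma$ produces against $p$. We regard $d^0,d^1,x,y,\xi,\eps$ as functions of $p$. The first four are continuous. Since $\sigma$ is winning, rule 1 gives:
\begin{itemize}
\item[$(*)$] An entry of \eqref{list} played by $\sigma$ is well-founded whenever all the earlier entries of the opponent are well-founded.
\end{itemize}

Fix $i<\omega$ and $s\in\WF^{i+1}$, and consider the sets
\begin{align*}
X^0_s&=\{p: c^0\rest(i+1)=s\},\\
X^1_s&=\{p: c^1\rest(i+1)=s,\ x\in U_y,\text{ and $W^\xi_{c^0_j}$ is well-founded for all $j$}\}.
\end{align*}
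The first is closed. The second is in $\bS$ by clause 2 of Lemma~\ref{stages} and closure under countable intersections.

Suppose $p\in X^0_s$. The opponent's entries before $W^\xi_{d^0_i}$ are among the relations $W^\xi_{s_j}$ with $j\leq i$, which are well-founded. So $W^\xi_{d^0_i}$ is well-founded by $(*)$.

Suppose $p\in X^1_s$. The opponent's entries before $W_{d^1_i}$ are among the $W^\xi_{c^0_j}$ with $j<\omega$ and the $W_{s_j}$ with $j\leq i$. These are well-founded, so $W_{d^1_i}$ is well-founded by $(*)$.

The set $\{(p,u,v):(u,v)\in W^\xi_{d^0_i}\}$ is in $\bS$ by clause 1 of Lemma~\ref{stages}. The set $\{(p,u,v):(u,v)\in W_{d^1_i}\}$ is in $\bS$ as a continuous preimage of $U$. Two applications of Lemma~\ref{bounded} now show that
\[
h(s)=\max\Bigl(\,\sup_{p\in X^0_s}\bigl|W^\xi_{d^0_i}\bigr|,\ \sup_{p\in X^1_s}\bigl|W_{d^1_i}\bigr|\Bigr)
\]
is less than $\theta$. Let
\[
C=\{c\in\WF^\omega: |W_{c_{i+1}}|\geq h(c\rest(i+1))\text{ for all }i<\omega\}.
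\]
By ${\sf DC}_{\bR}$, every member of $\WF$ is the first term of a sequence in $C$. This proves clause 1.

For clause 2, let $p=(z,c^0,c^1)$ with $c^0,c^1\in C$. All the opponent's entries are well-founded, so by $(*)$ all entries are. Moreover, $p\in X^\eps_{c^\eps\rest(i+1)}$ for every $i$. Recalling that $\xi=\infty$ when $\eps=0$, we get in either case
\[
\bigl|W_{d^\eps_i}\bigr|\leq h(c^\eps\rest(i+1))\leq\bigl|W_{c^\eps_{i+1}}\bigr|
\qquad\text{for all }i.
\]
Hence $\|d^\eps\|\leq\|c^\eps\|$, and $\gamma=\|c^\eps\|$.
\end{proof}

\subsection{The diagonal argument}

By ${\sf AD}$, one of the players has a winning strategy $\sigma$. Let $C$ be given by Lemma~\ref{dictate}.

\medskip\noindent
\textbf{Case 1: $\sigma$ is a strategy for I.} Pick $c\in C$, and then pick $y$ with $U_y=A_{\|c\|}$. Let II play $(y,c,c)$ against $\sigma$. All entries of \eqref{list} are well-founded, and $\gamma=\|c\|$ whatever the value of $\eps$. So II wins this run, a contradiction.

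\medskip\noindent
\textbf{Case 2: $\sigma$ is a strategy for II.} Pick $c^0,c^1\in C$ with $\|c^0\|\neq\|c^1\|$. The sets $A_{\|c^0\|}$ and $A_{\|c^1\|}$ differ. After exchanging $c^0$ and $c^1$ if necessary, we may fix
\[
x\in A_{\|c^0\|}\setminus A_{\|c^1\|}.
\]
Let I play $(x,c^0,c^1)$ against $\sigma$. All entries of \eqref{list} are well-founded and $\gamma=\|c^\eps\|$. Since II wins, $U_y=A_{\|c^\eps\|}$. If $x\notin U_y$, then $\eps=0$, so $x\in A_{\|c^0\|}=U_y$. If $x\in U_y$, then $\eps=1$, so $x\notin A_{\|c^1\|}=U_y$. Both are impossible.

\medskip
This proves Theorem~\ref{general}. By Review~\ref{projective}, Theorem~\ref{main} follows.\hfill$\square$

\subsection{Regular Suslin cardinals}

\begin{proof}[Proof of Corollary~\ref{suslin}]
We quote one consequence of the classification of the Suslin cardinals under ${\sf AD}^+$: if $\kappa$ is an uncountable regular Suslin cardinal, then $S(\kappa)=\exists^{\bR}\bG$ for a $\bP^1_1$-like pointclass $\bG$. See \cite[Section 3]{Jackson}, in particular 3.8 and 3.28. If $\kappa$ is not a limit of Suslin cardinals, $\bG$ is a scaled level of a projective-like hierarchy. Otherwise $\bG$ is the Steel pointclass at $\kappa$, whose properties for regular $\kappa$ are summarized in \cite[Section 3]{JSS}.

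Since ${\sf AD}^+$ includes ${\sf DC}_{\bR}$, Theorem~\ref{general} shows that $\theta(S(\kappa))$ is $S(\kappa)$-unreachable. By the Kunen--Martin theorem $\theta(S(\kappa))\leq\kappa^+$, so $\kappa^+$ is $S(\kappa)$-unreachable as well.
\end{proof}

\end{document}
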